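\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}

\title{A $k$-in-a-tree structure theorem, and stable sets in graphs
with no induced subdivision of a subcubic graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The three-in-a-tree theorem of Chudnovsky and Seymour says that if no
induced tree covers three given vertices, then the graph has an
extended strip decomposition. We prove an approximate version in which
the tree is replaced by a subdivision of any fixed graph $H$ of maximum
degree at most three. If a graph with $n$ vertices, $m$ edges and a set
of terminals has no induced subdivision of $H$ whose leaves are
terminals, then after deleting $O(\sqrt{n+m}\log^4 n)$ vertices it has
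an extended strip decomposition in which every particle holds at most
half of the terminals.

From a weighted form of this theorem we obtain a quasi-polynomial time
approximation scheme and a $2^{O(n^{2/3}\log^4 n)}$ time exact
algorithm for the maximum weight stable set problem in graphs with no
induced subdivision of $H$. This proves a conjecture of Chudnovsky,
Pilipczuk, Pilipczuk and Thomass\'e, who stated it for forests $H$.
Under the Exponential Time Hypothesis, neither an approximation scheme
of this kind nor a subexponential algorithm exists for any other $H$.
\end{abstract}

\noindent AMS Mathematics Subject Classification: 05C75, 05C85, 05C69,
68R10, 68W25

\noindent Key words: three-in-a-tree, $k$-in-a-tree, induced
subdivision, extended strip decomposition, separator, stable set.

\section{Introduction}

To work in a class defined by excluded induced subgraphs, one often has
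to connect some vertices by an induced tree, or to understand why this
is impossible. The basic tool is the \emph{three-in-a-tree} theorem of
Chudnovsky and Seymour. It says that the obstruction is an
\emph{extended strip decomposition}, which presents the graph as a line
graph whose vertices are replaced by larger pieces. The parts of such
a decomposition are called \emph{particles}; definitions are in
Section~\ref{sec:esd}.

\begin{theorem}[see \cite{cs}, and \cite{majewski} for this form]
\label{th:cs}
Let $G$ be a connected graph and $z_1,z_2,z_3$ be distinct vertices of
$G$. In polynomial time one can find either an induced tree covering
$z_1,z_2,z_3$, or a rigid extended strip decomposition of $G$ in which
$z_1,z_2,z_3$ are peripheral.
\end{theorem}

For more than three vertices, the obstructions have been described
under assumptions on the girth. Derhy, Picouleau and
Trotignon~\cite{dpt} did this for four vertices in a triangle-free
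graph, and Liu and Trotignon~\cite{lt} for $k\geq5$ vertices in a graph
of girth at least $k$. Here we look for a description that holds in
all graphs and also controls the shape of the tree. In return, we let
the covered vertices be chosen from a large set of terminals, and we
allow a few vertices to be deleted. In particular, our result is not a
decision algorithm for $k$ prescribed vertices.

A description of this kind is what is needed for the maximum weight
stable set problem (MWSS). Chudnovsky, Pilipczuk, Pilipczuk and
Thomass\'e used Theorem~\ref{th:cs} to obtain a quasi-polynomial time
approximation scheme (QPTAS) and a subexponential algorithm for MWSS in
graphs that exclude a subdivided claw. They proposed the following,
where \emph{subcubic} means of maximum degree at most three.

\begin{conjecture}[see \cite{cppt}]
\label{conj}
For every subcubic forest $H$, MWSS has a QPTAS and a subexponential
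time algorithm in graphs with no induced subdivision of $H$.
\end{conjecture}

They proved it when $H$ has at most three vertices of degree three,
with exact running time $2^{O(n^{40/41}\log n)}$. When every component
of $H$ is a path or a subdivided claw, faster algorithms were given by
Majewski et al.~\cite{majewski}, and then an exact quasi-polynomial
algorithm by Gartland et al.~\cite{gartland}. In another direction,
Korhonen and Lokshtanov extended the separator theorems for string
graphs of Matou\v{s}ek~\cite{matousek} and Lee~\cite{lee}.

\begin{theorem}[see \cite{kl}]
\label{th:kl}
Graphs that exclude a fixed induced minor have balanced separators of
size $O(\sqrt m)$, and a maximum stable set in such a graph can be found
in time $2^{n^{2/3}\log^{O(1)}n}$.
\end{theorem}

A class that excludes an induced minor also excludes all induced
subdivisions of some subcubic graph. The converse is false: line graphs
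have no induced claw, but they have all graphs as induced minors, and
need not have small separators. We show that line graphs are
essentially the only reason for this.

Our main result, Theorem~\ref{th:main}, holds for every subcubic graph
$H$. In its unweighted form, it states that a graph with a set of
terminals either contains an induced subdivision of $H$ whose leaves
are terminals, or has a set of $O(\sqrt{n+m}\log^4n)$ vertices whose
deletion leaves an extended strip decomposition with at most half of
the terminals in each particle. When $H$ is a tree with $k$ leaves,
this is the $k$-in-a-tree theorem of the title. In
Theorem~\ref{th:algo} we deduce Conjecture~\ref{conj}, for all subcubic
graphs rather than for forests only, and with the exponent $2/3$ of
Theorem~\ref{th:kl}. Theorem~\ref{th:dicho} shows that no further graph
$H$ can be included, unless the Exponential Time Hypothesis fails.

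The proof has three steps. In Section~\ref{sec:tripods}, we apply
Theorem~\ref{th:cs} repeatedly. We obtain either the decomposition, or
many subdivided claws with no edges between them, each leg of which
receives a large flow from the terminals. The difficulty is that the
flow towards one leg may always run into another leg first. In
Section~\ref{sec:junctions}, we grow all the legs again from their
centers, always extending the one that receives least. This gives every
leg its own share of the flow, unless many flow paths reach two legs at
the same vertex. Section~\ref{sec:link} shows that in this last case,
the two legs alone provide all the branch vertices of $H$. In both
cases, the edges of $H$ are then realized by random paths.

Several ideas are borrowed. Applying Theorem~\ref{th:cs} to three
pieces of a Gy\'arf\'as path comes from~\cite{cppt,majewski}. Drawing
paths from flows so that they do not touch is the method of~\cite{kl},
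which builds on~\cite{matousek,lee}. The recursion on particles and
the removal of heavy vertices in the QPTAS are from~\cite{cppt}.

\subsection*{Notation, convention, remarks}

Graphs are finite and simple. A \emph{path} or a \emph{tree} of $G$ is
always induced, and $G$ \emph{contains} a graph if it has an induced
copy of it. We identify induced subgraphs with their vertex sets. We
write $N[A]$ for the set formed by $A$ and all neighbors of its
vertices, and $N(A)=N[A]\sm A$. Sets $A$ and $B$ \emph{touch} if
$N[A]\cap B\neq\emptyset$, and are \emph{anticomplete} otherwise. A
\emph{leaf} is a vertex of degree one.

Throughout, $n\geq2$ is an upper bound on the number of vertices of
$G$, $m$ is its number of edges, and $\ell=\lceil\log_2n\rceil$. The
graph $H$ is fixed; constants and degrees of polynomials may depend on
it. Functions on vertices take non-negative rational values and are
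extended to sets by summation. We use a \emph{cost} $\mu$ and a
\emph{mass} $\nu$. A \emph{terminal} is a vertex of positive mass, and
a subdivision of $H$ is \emph{rooted} if all its leaves are terminals.
We put
\[
 \|\mu\|=\Bigl(\sum_{v\in V(G)}\mu(v)\,\mu(N[v])\Bigr)^{1/2}.
\]
When all costs are 1, we have $\|\mu\|^2=|V(G)|+2m$.

\section{Extended strip decompositions}
\label{sec:esd}

An \emph{extended strip decomposition} of $G$ consists of a graph $F$,
called the \emph{pattern}, and of a partition of $V(G)$ into possibly
empty sets $\eta(x)$, $\eta(xy)$, $\eta(xyz)$ indexed by the vertices,
edges and triangles of $F$. Each set $\eta(xy)$ comes with two subsets
$\eta(xy,x)$ and $\eta(xy,y)$. For distinct edges $xy,xz$ of $F$, all
edges between $\eta(xy,x)$ and $\eta(xz,x)$ are present. Every other
edge of $G$ between different sets of the partition joins some
$\eta(x)$ to $\eta(xy,x)$, or some $\eta(xyz)$ to
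$\eta(xy,x)\cap\eta(xy,y)$.

The decomposition is \emph{rigid} if no set $\eta(xy,x)$ is empty. A
vertex $v$ is \emph{peripheral} if $\eta(xy,x)=\{v\}$ for some leaf $x$
of $F$. The \emph{particles} are the sets $\eta(x)$, the sets
$\eta(xyz)$ and, for every edge $xy$ taken in either order, the sets
\[
 \eta(xy)\sm(\eta(xy,x)\cup\eta(xy,y)),\qquad
 (\eta(x)\cup\eta(xy))\sm\eta(xy,y),
\]
\[
 A_{xy}=\eta(x)\cup\eta(y)\cup\eta(xy)\cup\bigcup_z\eta(xyz).
\]

A decomposition can be restricted to an induced subgraph by
intersecting all its sets with that subgraph. A set anticomplete to the
decomposed graph can be added as $\eta(x)$ for a new isolated vertex
$x$ of $F$. All our decompositions arise from rigid ones by these two
operations. So their patterns have at most $n$ edges, and they have at
most $5n$ non-empty particles. We need four known facts.

\begin{lemma}[see \cite{majewski}]
\label{l:border}
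In a rigid extended strip decomposition, every particle is included in
a particle $A$ such that $N(A)\subseteq N[u]\cup N[v]$ for some
vertices $u,v$.
\end{lemma}

\begin{proof}
If $x$ is isolated in $F$, then $N(\eta(x))$ is empty. Every other
particle is included in some $A_{xy}$. A vertex of $N(A_{xy})$ lies in
$\eta(xz,x)$ or $\eta(yz,y)$ for some $z\neq x,y$. So any
$u\in\eta(xy,x)$ and $v\in\eta(xy,y)$ will do.
\end{proof}

\begin{lemma}[{see \cite[Lemma 6.8]{cppt}, and \cite{majewski} for this form}]
\label{l:three}
Consider an extended strip decomposition of $G$ and three pairwise
anticomplete paths of $G$, each with a peripheral end. Then no particle
touches all three paths.
\end{lemma}

The next lemma is obtained by a reduction to maximum weight matching.

\begin{lemma}[{see \cite[Section 3]{cppt}}]
\label{l:match}
Suppose we are given a graph $G$ with weights $w$, an extended strip
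decomposition of $G$, and a stable set $I_A\subseteq A$ for every
particle $A$. In polynomial time one can compute a stable set $I^*$ of
$G$ with the following property. Every stable set of $G$ is covered by
a family $\mathcal A$ of pairwise disjoint particles such that
$w(I^*)\geq\sum_{A\in\mathcal A}w(I_A)$.
\end{lemma}

\begin{lemma}[Gy\'arf\'as' path argument, see \cite{cppt}]
\label{l:gy}
In a connected graph $G$ of mass at most 1, one can find in polynomial
time a path $Q$ such that every component of $G\sm N[Q]$ has mass at
most $1/2$.
\end{lemma}

\begin{proof}
Start with $C_0=G$ and any vertex $v_1$. Suppose that
$G\sm N[\{v_1,\dots,v_i\}]$ has a component $C_i$ of mass more than
$1/2$. Then $C_i\subseteq C_{i-1}$. Since $C_{i-1}$ is connected and
touches $v_i$, some vertex $v_{i+1}\in C_{i-1}\cap N(v_i)$ has a
neighbor in $C_i$. It extends the path, and we continue.
\end{proof}

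\section{Linking vertices to two paths}
\label{sec:link}

\begin{lemma}
\label{l:two}
Let $B,B'$ be anticomplete paths. Let $y_1,y_2,y_3$ be distinct
pairwise non-adjacent vertices of $N(B)\cap N(B')$. Then
$B\cup B'\cup\{y_1,y_2,y_3\}$ contains a tree that covers
$y_1,y_2,y_3$.
\end{lemma}

\begin{proof}
Let $R$ be a minimal subpath of $B$ in which all three vertices have a
neighbor. If $R$ is a single vertex, we have the tree. Otherwise let
$p,q$ be its ends. By minimality and up to a relabelling, $p$ is the
only neighbor of $y_1$ in $R$, and $q$ is the only neighbor of $y_3$ in
$R$. If $y_2$ has only one neighbor in $R$, we again have the tree. If
not, its first and last neighbors along $R$ give a path from $y_1$ to
$y_2$ anticomplete to $y_3$, and a path from $y_2$ to $y_3$
anticomplete to $y_1$.

So we may assume that at least two of the three pairs are joined
through $B$ by a path anticomplete to the third vertex, and likewise
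for $B'$. Choose one such path through $B$, and one through $B'$ for a
different pair. Their union is a path that covers $y_1,y_2,y_3$.
\end{proof}

We now show that two paths with many common neighbors allow $h$
simultaneous uses of Lemma~\ref{l:two}. For an integer $h\geq1$, put
\[
 \alpha=\frac1{2h^2},\qquad \gamma=\frac{\alpha^2}{48},\qquad
 \theta=\frac{\gamma}{\ell}.
\]

\begin{lemma}
\label{l:ladder}
Let $P,P'$ be anticomplete paths. Let $\lambda$ be a probability
distribution on $N(P)\cap N(P')$ such that $\lambda(N(p))\leq\theta$
for all $p\in P\cup P'$. Then $P\cup P'$ contains $2h$ pairwise
anticomplete paths $B_1,B'_1,\dots,B_h,B'_h$ such that for every $i$,
\[
 \lambda\Bigl((N(B_i)\cap N(B'_i))\sm
 \bigcup_{j\neq i}N[B_j\cup B'_j]\Bigr)\geq\gamma\theta^2 .
\]
They can be found in time $n^{O(h)}$, by trying all choices.
\end{lemma}

\begin{proof}
We maintain a set $Y\subseteq N(P)\cap N(P')$ and a partition of $P$
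and of $P'$ into subpaths, called \emph{blocks}, such that
$\lambda(N(B)\cap Y)\leq\theta$ for every block $B$. At the start,
$Y=N(P)\cap N(P')$ and the blocks are single vertices.

A \emph{rung} is an ordered triple $(y,B,B')$, where $B,B'$ are
anticomplete blocks and $y\in Y\cap N(B)\cap N(B')$. The two blocks may
lie on the same path. Let $\Lambda$ be the sum of $\lambda(y)$ over all
rungs. Every vertex of $Y$ has neighbors in both paths, so
$2\lambda(Y)\leq\Lambda\leq n^2$. A \emph{random rung} is drawn with
probability $\lambda(y)/\Lambda$.

The \emph{shadow} of $(y,B,B')$ is the set of vertices of $Y$ with a
neighbor in $B$, in $B'$, or in a block consecutive to one of them. Its
$\lambda$-measure is at most $6\theta$. A vertex is \emph{popular} if it
lies in the shadow of a random rung with probability at least $\alpha$.
So the popular vertices have measure at most $6\theta/\alpha$.

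We repeat the following round. First we merge consecutive blocks for
as long as the condition on blocks allows it. Then, if the vertex of a
random rung is popular with probability at least $\alpha$, we remove
all popular vertices from $Y$. Otherwise we stop.

Merging does not increase $\Lambda$, because distinct new rungs come
from distinct old ones. A removal multiplies $\Lambda$ by at most
$1-\alpha$. The first $3\ell/\alpha$ removals take away a measure of at
most $18\ell\theta/\alpha^2<1/2$. If they all took place, we would get
$1\leq\Lambda\leq n^2e^{-3\ell}<1$. So we stop earlier, with
$\lambda(Y)\geq1/2$.

Let $q$ be the final number of blocks, and let $d(y)$ be the number of
blocks in which $y$ has a neighbor. Since $\theta<1/2$, each of $P,P'$
has at least two blocks. Hence there are at least $q/3$ disjoint pairs
of consecutive blocks. None of them can be merged, so
$\sum_{y\in Y}\lambda(y)d(y)\geq q\theta/3$. A vertex $y\in Y$ is in at
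least $d(y)\max(1,d(y)-3)\geq d(y)^2/4$ rungs. By the Cauchy--Schwarz
inequality,
\[
 \Lambda\geq q^2\theta^2/36 .
\]

Draw $h$ independent random rungs $(y_i,B_i,B'_i)$. Let $Y_i$ be the
set of vertices of $Y\cap N(B_i)\cap N(B'_i)$ that lie in the shadow of
none of the other $h-1$ rungs. The probability that $y_i$ is popular is
less than $\alpha$. For $j\neq i$, so is the probability that $y_i$ is
not popular and lies in the $j$-th shadow. Hence, with probability at
least $1-h^2\alpha=1/2$, we have $y_i\in Y_i$ for all $i$.

Now fix all rungs but the $i$-th. Then $Y_i$ depends only on the pair
$(B_i,B'_i)$, and the probability that a given pair is drawn together
with a vertex of its set $Y_i$ is $\lambda(Y_i)/\Lambda$. So the
probability that $y_i\in Y_i$ and $\lambda(Y_i)<\gamma\theta^2$ is at
most $q^2\gamma\theta^2/\Lambda\leq36\gamma$. As $36\gamma h<1/2$, some
draw satisfies $y_i\in Y_i$ and $\lambda(Y_i)\geq\gamma\theta^2$ for
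all $i$. For $j\neq i$, the vertex $y_i$ is outside the $j$-th shadow,
so $B_i$ and $B'_i$ are neither equal nor consecutive to $B_j$ or
$B'_j$. Thus the $2h$ blocks are pairwise anticomplete.
\end{proof}

\section{The tripods}
\label{sec:tripods}

In this section and the next, $h\geq1$ is fixed, $G$ has total mass 1,
and $\Delta>0$ is a rational number such that
\[
 \|\mu\|\leq\Delta\qquad\text{and}\qquad
 \mu(N[v])\leq\Delta\quad\text{for all }v\in V(G).
\]
With $\gamma$ and $\theta$ as above, we put
\[
 r=3h,\qquad f=2r\Delta,\qquad b=\frac{8r^3f}{\gamma\theta^2},\qquad
 K=70hb,\qquad \kappa=\frac f{4K}.
\]
Thus $K=O(\Delta\ell^2)$ and $1/\kappa=O(\ell^2)$. Note that
$b\geq16r^4\Delta$, that $K\kappa=f/4\leq b/4$, and that $\kappa<1/2$.

A set $X$ \emph{splits} $G$ if $\mu(X)\leq K$ and every component of
$G\sm X$ has mass at most $1-\kappa$. If $\mu(X)\leq K$ and $X$ does
not split $G$, we denote by $D(X)$ the unique component of $G\sm X$ of
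mass more than $1-\kappa$. If $X\subseteq X'$ then
$D(X')\subseteq D(X)$.

Finding a set that splits $G$ is an outcome of each of the next three
lemmas. So whenever their proofs construct a set $X$ of cost at most
$K$, we test it and stop if it splits $G$. We may therefore assume that
$D(X)$ exists for all these sets.

A \emph{flow} gives non-negative amounts to oriented paths of $G$, so
that the total amount of the paths containing a vertex $v$ is at most
$\mu(v)$. Its \emph{value} is the sum of all amounts. A flow is a
\emph{supply} if, for all $v$, the paths starting at $v$ have total
amount at most $K\nu(v)$. It is a supply \emph{to} $Y$ if its paths end
in $Y$. Let $\rho(A)$ be the maximum value of a supply to $N[A]$. The
function $\rho$ is monotone and subadditive, and
$\rho(\{v\})\leq\Delta$ for all $v$. By the max-flow min-cut theorem,
\[
 \rho(A)=\min_{X\subseteq V(G)}\bigl(\mu(X)+K\nu(R_X)\bigr),
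\]
where $R_X$ is the union of the components of $G\sm X$ that meet
$N[A]$. A maximum supply and a minimizing set $X(A)$ can be computed in
polynomial time. The formula has two consequences.

\begin{enumerate}
\item[(1)] If $A$ is anticomplete to $D(X)$, then
$\rho(A)\leq\mu(X)+K\kappa$.
\item[(2)] If $\rho(A)\leq K/2$, then $\mu(X(A))\leq\rho(A)$ and $A$ is
anticomplete to $D(X(A))$.
\end{enumerate}

Indeed, in (1) the set $R_X$ is disjoint from $D(X)$. In (2) the set
$R_{X(A)}$ has mass at most $1/2$, so $D(X(A))$ is not one of its
components.

A \emph{tripod} is a tree with exactly three leaves. Its \emph{center}
is its vertex of degree three, and its \emph{legs} are the three paths
left when the center is deleted. A tripod is \emph{good} if
$b\leq\rho(L)\leq b+\Delta$ for each leg $L$. A good tripod $T$
satisfies $\rho(T)\leq3b+4\Delta\leq4b$.

\begin{lemma}
\label{l:tripods}
In polynomial time, one can find one of the following:
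\begin{itemize}
\item a set that splits $G$;
\item a set $X$ with $\mu(X)\leq K$, and an extended strip
decomposition of $G\sm X$ whose particles have mass at most $1/2$;
\item $h$ pairwise anticomplete good tripods.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that we have $i<h$ pairwise anticomplete good tripods, and let
$T$ be their union. We find another one, or one of the first two
outcomes. Put $X_0=X(T)$. By (2), $\mu(X_0)\leq4(h-1)b$ and $T$ is
anticomplete to $D(X_0)$.

Let $Q$ be the path given by Lemma~\ref{l:gy} in $D(X_0)$. We claim
that $\rho(Q)>K/2$. Otherwise $X_0\cup X(Q)$ has cost at most $K$, and
by (2), $D(X_0\cup X(Q))$ is a connected subset of $D(X_0)\sm N[Q]$ of
mass more than $1/2$. This contradicts the choice of $Q$.

Starting from one end of $Q$, we cut off consecutive pieces
\[
 P_1,\ Q_1,\ \text{one vertex},\ P_2,\ Q_2,\ \text{one vertex},\
 P_3,\ Q_3 .
\]
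Each $P_j$ is as short as possible with $\rho(P_j)\geq b$, and each
$Q_j$ is as short as possible with $\rho(Q_j)\geq10hb$. Adding a vertex
increases $\rho$ by at most $\Delta$. So if $Q$ ran out before the end,
subadditivity would give $\rho(Q)\leq3b+30hb+8\Delta\leq K/2$. Hence
all the pieces exist.

Put $X_1=X_0\cup X(P_1\cup P_2\cup P_3)$. By (2), $\mu(X_1)\leq4hb$ and
the paths $P_j$ are anticomplete to $D(X_1)$. Since
$10hb>4hb+2\Delta+K\kappa$, (1) gives:

\begin{enumerate}
\item[(3)] If $\mu(X)\leq4hb+2\Delta$, then $Q_1,Q_2,Q_3$ all touch
$D(X)$.
\end{enumerate}

In particular, the graph $G'$ induced by
$D(X_1)\cup Q_1\cup Q_2\cup Q_3$ is connected. Let $z_j$ be the first
vertex of $Q_j$. The path $P_j$ is disjoint from $G'$, and the only
edge between them joins the last vertex of $P_j$ to $z_j$. We apply
Theorem~\ref{th:cs} to $G'$ and $z_1,z_2,z_3$.

\medskip\noindent{\bf Case 1:} we obtain a tree covering $z_1,z_2,z_3$.
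Adding $P_1,P_2,P_3$ to it gives a tree. Its minimal subtree including
$P_1,P_2,P_3$ is a tripod, and each leg includes one of the $P_j$. We
shorten each leg, keeping the end next to the center, to the shortest
path $L$ with $\rho(L)\geq b$. The result is a good tripod. It lies in
$D(X_0)$, so it is anticomplete to $T$.

\medskip\noindent{\bf Case 2:} we obtain a rigid decomposition of $G'$
in which $z_1,z_2,z_3$ are peripheral. Suppose that a particle $A$ has
mass more than $1/2$. By Lemma~\ref{l:border}, we may assume that
$\mu(N_{G'}(A))\leq2\Delta$. Put $X_2=X_1\cup N_{G'}(A)$. The set
$D(X_2)$ is a connected subset of $G'$ that avoids $N_{G'}(A)$, and it
meets $A$ because both have mass more than $1/2$. So
$D(X_2)\subseteq A$. By (3), the paths $Q_1,Q_2,Q_3$ all touch $A$,
contrary to Lemma~\ref{l:three}.

Hence all particles have mass at most $1/2$. We restrict the
decomposition to $D(X_1)$ and add the rest of $G\sm X_1$ as one new
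particle, of mass less than $\kappa$. This is the second outcome.
\end{proof}

\section{The junctions}
\label{sec:junctions}

Let $T$ be the union of $h$ pairwise anticomplete good tripods. By (2),
$\mu(X(T))\leq4hb$ and $T$ is anticomplete to $D=D(X(T))$.

A \emph{system of junctions} consists of pairwise anticomplete sets
$J_1,\dots,J_h\subseteq T$, whose union we denote by $J$, and of three
sets $Y_{i,1},Y_{i,2},Y_{i,3}$ for each $i$, called the \emph{ports} of
$J_i$. The three ports may coincide. We require the following.

\begin{enumerate}
\item[(J1)] Each port of $J_i$ is included in $N(J_i)$ and is
anticomplete to $J\sm J_i$.
\item[(J2)] If $y_1\in Y_{i,1}$, $y_2\in Y_{i,2}$, $y_3\in Y_{i,3}$ are
distinct and pairwise non-adjacent, then $J_i\cup\{y_1,y_2,y_3\}$
contains a tree that covers them.
\item[(J3)] There is a supply of value at least $f$ to each port, whose
paths meet $N[J]$ only in their last vertex.
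\end{enumerate}

\begin{lemma}
\label{l:junctions}
Given $T$, one can find in polynomial time a set that splits $G$ or a
system of junctions.
\end{lemma}

\begin{proof}
Let $L_1,\dots,L_r$ be the legs of the tripods. They are pairwise
anticomplete, and we orient them away from the centers. For each $a$,
take a supply of value $b$ to $N[L_a]$. Discard its paths that start
outside $D$ or touch one of the $h$ centers. The amount lost is at most
$K\kappa+h\Delta\leq b/2$. Let $\mathcal Q$ be the average of the $r$
resulting supplies. It is a supply, and for every $a$ its paths that
touch $L_a$ have total amount at least $b/(2r)$.

Consider a possibly empty initial subpath $U_a$ of each $L_a$, and let
$U$ be their union. If a path of $\mathcal Q$ meets $N[U]$, its
\emph{contact} is its first vertex in $N[U]$. The path starts outside
$N[T]$, so the contact is in $N(U)$. The \emph{owner} of the path is
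the least $a$ such that the contact has a neighbor in $U_a$. Let $g_a$
be the total amount owned by $a$, and let $g=g_1+\dots+g_r$.

We start with all $U_a$ empty. As long as $U_a\neq L_a$ for all $a$, we
choose $a$ with $g_a$ minimum and add to $U_a$ the next vertex $v$ of
$L_a$. A path that gains an owner or changes owner at this step meets
$N[v]$, and its new owner is $a$. So $g_a$ increases by at most
$\Delta$, no other $g_{a'}$ increases, and $g$ does not decrease. Before
the step we had $g_a\leq g/r$. Hence, at all times,
\[
 g_{a'}\leq g/r+\Delta\qquad\text{for all }a'.
\]
When we stop, $U$ includes a whole leg, so $g\geq b/(2r)$. Then for
every $a$,
\[
 g_a\geq g-(r-1)\Bigl(\frac gr+\Delta\Bigr)
 \geq\frac b{2r^2}-r\Delta\geq\frac b{4r^2}.
\]
We now keep only the paths that have a contact, and cut each of them
at its contact.

\medskip\noindent{\bf Case 1:} for all $a\neq a'$, the paths that end
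in $N(U_a)\cap N(U_{a'})$ have total amount at most $b/(8r^3)$. Let
$J_i$ be formed by the center of the $i$-th tripod and its three paths
$U_a$. For each of these, take the port $N(U_a)\sm N[J\sm U_a]$. Then
(J1) holds. For (J2), keep each of the three paths $U_a$ only up to the
first neighbor of the vertex chosen in its port. Since no path of
$\mathcal Q$ touches a center, the amount that ends in each port is at
least $b/(4r^2)-r\cdot b/(8r^3)=b/(8r^2)\geq f$. So (J3) holds.

\medskip\noindent{\bf Case 2:} for some $a\neq a'$, the paths that end
in $N(U_a)\cap N(U_{a'})$ have total amount more than $b/(8r^3)$. Draw
one of them with probability proportional to its amount, and let
$\lambda$ be the distribution of its last vertex. For every vertex $p$
we have $\lambda(N(p))\leq8r^3\Delta/b\leq\theta$. So
Lemma~\ref{l:ladder} applies to $U_a$ and $U_{a'}$. Put
$J_i=B_i\cup B'_i$, and let all three ports of $J_i$ be
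$(N(B_i)\cap N(B'_i))\sm N[J\sm J_i]$. Then (J1) holds, and (J2) is
Lemma~\ref{l:two}. The amount that ends in each port is at least
$\gamma\theta^2b/(8r^3)=f$. As $J\subseteq U$, (J3) holds.
\end{proof}

\begin{lemma}
\label{l:connect}
Let $H$ be a graph with $h$ vertices of degree three, whose other
vertices are pairwise non-adjacent leaves. Suppose that $G$ contains no
rooted subdivision of $H$. Given $T$ and a system of junctions, one can
find in polynomial time a set that splits $G$.
\end{lemma}

\begin{proof}
We assume that none of the sets constructed below splits $G$, and we
build a rooted subdivision of $H$. Number the vertices of degree three
of $H$ from 1 to $h$, and assign the three ports of $J_i$ to the three
edges at vertex $i$. To an edge at a leaf we assign, for that end, the
set $Z$ of terminals outside $N[J]$. So each edge $e$ of $H$ receives
two sets $Y_e$ and $Y'_e$, and they are disjoint by (J1).

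Let $G_e$ be the graph induced by $Y_e\cup Y'_e\cup(V(G)\sm N[J])$.
Compute a set $W$ of minimum cost that meets all paths of $G_e$ from
$Y_e$ to $Y'_e$. We claim that $\mu(W)\geq f/2$. Otherwise $X(T)\cup W$
has cost at most $K$; put $D'=D(X(T)\cup W)$. Since $D'\subseteq D$, it
is a connected subset of $G_e\sm W$ that avoids $N[J]$. It has positive
mass, so it meets $Z$. If $Y_e$ is a port, consider its supply from
(J3). The paths that meet $W$ or start outside $D'$ have total amount
at most $f/2+K\kappa<f$. So some path of $G_e\sm W$ joins $D'$ to
$Y_e$. The same holds for $Y'_e$. In all cases $Y_e$ and $Y'_e$ are
connected in $G_e\sm W$, a contradiction. This proves the claim.

By the max-flow min-cut theorem, $G_e$ has a flow of value
$f/2=r\Delta$ from $Y_e$ to $Y'_e$. By shortening its paths, we may
assume that they are induced and meet $Y_e\cup Y'_e$ only in their two
ends. So their interior vertices are outside $N[J]$. Independently for
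each $e$, draw a path $R_e$ from this flow with probability
proportional to its amount. A vertex $v$ lies on $R_e$ with probability
at most $\mu(v)/(r\Delta)$. For $e\neq e'$, the probability that $R_e$
and $R_{e'}$ touch is therefore at most
\[
 \sum_{v}\sum_{u\in N[v]}\frac{\mu(v)\mu(u)}{r^2\Delta^2}
 =\frac{\|\mu\|^2}{r^2\Delta^2}\leq\frac1{r^2}.
\]
Since $H$ has at most $r$ edges, there is a draw in which the paths
$R_e$ are pairwise anticomplete.

For each $i$, three ends of these paths lie in the ports of $J_i$. They
are distinct and pairwise non-adjacent, and by (J1) no other vertex of
the paths touches $J_i$. Take a minimal tree that covers them as in
(J2). All its leaves are among the three ends, and each of these ends
has exactly one further neighbor, along its path $R_e$. So the $h$
trees and the paths $R_e$ together induce a subdivision of $H$. Its
leaves are in $Z$, so it is rooted.
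\end{proof}

\section{The main result}
\label{sec:main}

\begin{theorem}
\label{th:main}
For every subcubic graph $H$ there is a constant $c$ with the following
property. Let $G$ be a graph on at most $n$ vertices, with a cost $\mu$
and a mass $\nu$. Then at least one of the following holds:
\begin{itemize}
\item $G$ contains a rooted subdivision of $H$;
\item there are a set $X$ with $\mu(X)\leq c\,\|\mu\|\,\ell^4$ and an
extended strip decomposition of $G\sm X$ whose particles have mass at
most $\nu(G)/2$.
\end{itemize}
When the first outcome fails, the set and the decomposition can be
computed in polynomial time.
\end{theorem}

\begin{proof}
Attach new leaves to the vertices of $H$ of degree zero or two until
they have degree three, and replace every component that is a single
edge by $K_{1,3}$. A rooted subdivision of the new graph contains a
rooted subdivision of $H$. So we may assume that $H$ is as in
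Lemma~\ref{l:connect}, and that the first outcome fails.

If $\|\mu\|=0$, take $X=V(G)$. Otherwise choose a rational $\Delta$
with $\|\mu\|\leq\Delta\leq2\|\mu\|$. We start with
$X=\{v:\mu(N[v])>\Delta\}$, which has cost at most
$\|\mu\|^2/\Delta\leq\Delta$.

Suppose that $G\sm X$ has a component $C$ with $\nu(C)>\nu(G)/2$. The
graph $C$, with cost $\mu$ and mass $\nu/\nu(C)$, satisfies the
assumptions of Section~\ref{sec:tripods}. By Lemmas~\ref{l:tripods},
\ref{l:junctions} and~\ref{l:connect}, we find a set $X'$ of cost at
most $K$ that either splits $C$, or comes with a decomposition of
$C\sm X'$ whose particles $A$ satisfy $\nu(A)\leq\nu(C)/2$. We add $X'$
to $X$. In the second case, we add the rest of $G\sm X$ as one new
particle, of mass less than $\nu(G)/2$, and we are done. In the first
case we repeat.

Each repetition multiplies the mass of $C$ by at most $1-\kappa$, so
there are at most $\lceil1/\kappa\rceil$ of them. If no component $C$
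as above remains, we take the components of $G\sm X$ as particles, with
an edgeless pattern. In all cases,
$\mu(X)\leq\Delta+K\lceil1/\kappa\rceil=O(\|\mu\|\ell^4)$.
\end{proof}

With unit costs, and with mass 1 on a set $Z$ and 0 elsewhere, we
obtain the following.

\begin{theorem}
\label{th:ktree}
Let $H$ be a subcubic tree with $k$ leaves. Let $G$ be a graph and
$Z\subseteq V(G)$. Then either $G$ contains a subdivision of $H$ whose
$k$ leaves are in $Z$, or one can delete $O(\sqrt{n+m}\log^4n)$
vertices so that the remaining graph has an extended strip
decomposition with at most $|Z|/2$ vertices of $Z$ in each particle.
\end{theorem}

We turn to stable sets. A decomposition of an induced subgraph of $G$
is \emph{balanced} if its particles have at most $|V(G)|/2$ vertices.
For an approximation scheme, the deleted set must meet an unknown
optimal solution in a small weight. This is the purpose of the costs:
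we use them in a standard multiplicative weights argument.

\begin{lemma}
\label{l:spread}
Let $H$ be subcubic and $0<\eps<1$. There are integers
$t=O(\ell/\eps)$ and $s=O(\ell^9/\eps^3)$ with the following property.
Given a graph $G$ on at most $n$ vertices that contains no subdivision
of $H$, one can compute in time polynomial in $n$ and $1/\eps$ sets
$S,X_1,\dots,X_t$ and a balanced extended strip decomposition of each
$G\sm X_j$, such that $|S|\leq s$ and every vertex outside $N[S]$ is in
at most $\eps t$ of the sets $X_j$.
\end{lemma}

\begin{proof}
Put $t=\lceil2\ell/\eps\rceil$, $\delta=(\eps/(4c\ell^4))^2$ and
$s=\lceil t/\delta\rceil$, where $c$ is from Theorem~\ref{th:main}.
Start with $S=\emptyset$ and unit costs. For $j=1,\dots,t$ we do the
following.

Let $M$ be the current total cost. While some vertex $v$ satisfies
$\mu(N[v])>\delta M$, add $v$ to $S$ and set the costs in $N[v]$ to
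zero. This happens at most $1/\delta$ times, and afterwards
$\|\mu\|\leq\sqrt\delta M$. Theorem~\ref{th:main} with unit masses
gives a set $X_j$ with $\mu(X_j)\leq\eps M/4$ and a balanced
decomposition of $G\sm X_j$. Double the costs in $X_j$.

At the end, the total cost is at most
$n(1+\eps/4)^t\leq2^{\ell+\eps t/2}\leq2^{\eps t}$. A vertex outside
$N[S]$ that is in exactly $i$ of the sets $X_j$ has cost $2^i$. So
$i\leq\eps t$.
\end{proof}

\begin{theorem}
\label{th:algo}
Let $H$ be a subcubic graph. In weighted graphs on $n$ vertices with no
induced subdivision of $H$, one can find deterministically:
\begin{itemize}
\item a stable set of maximum weight, in time $2^{O(n^{2/3}\log^4n)}$;
\item for any $0<\eps_0<1$, a stable set of weight at least $1-\eps_0$
times the maximum, in time $2^{O(\eps_0^{-4}\log^{16}n)}$.
\end{itemize}
In particular, Conjecture~\ref{conj} is true.
\end{theorem}

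\begin{proof}
Both algorithms are recursive, and solve graphs with at most one vertex
directly. We denote the weights by $w$.

We begin with the exact algorithm. While there is a vertex $v$ of
degree at least $n^{1/3}$, we branch: either we delete $v$, or we put
$v$ in the solution and delete $N[v]$. The second choice is made at
most $n^{2/3}$ times along a branch, so we obtain
$2^{O(n^{2/3}\log n)}$ graphs, each with at most $n^{4/3}$ edges. In
each of them, Theorem~\ref{th:main} with unit costs and masses gives a
set $X$ of size $O(n^{2/3}\log^4n)$ and a balanced decomposition of the
rest. For every stable subset $J$ of $X$, we put $J$ in the solution,
delete $X\cup N(J)$ and restrict the decomposition. We solve the at
most $5n$ non-empty particles recursively, and Lemma~\ref{l:match}
gives an optimal stable set of the remaining graph. We return the best
solution found. There are $2^{O(n^{2/3}\log^4n)}$ calls, each on at
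most $n/2$ vertices. Summing the exponents over the levels of the
recursion gives the stated time.

For the approximation, put $\eps=\eps_0/(2\ell)$, take $s,t$ from
Lemma~\ref{l:spread}, and put $p=\lceil s\ell/\eps\rceil$. These
numbers are the same in all recursive calls. On a graph $G$, we try
every stable set $J$ of size at most $p$, and apply
Lemma~\ref{l:spread} to $G\sm N[J]$. For each $j$, we treat the
particles of the $j$-th decomposition recursively, combine the answers
by Lemma~\ref{l:match}, and add $J$. We return the best stable set
found.

We claim that if $|V(G)|\leq2^i$, then the output has weight at least
$(1-2\eps)^i$ times the maximum. This is clear for $i=0$. Let
$i\geq1$, and let $I$ be an optimal stable set; we may assume that
$w(I)>0$. Call a vertex $v$ \emph{heavy} if
$w(N[v]\cap I)\geq\eps w(I)/s$. Draw $p$ vertices of $I$ independently,
with probabilities proportional to $w$. For a heavy vertex $v$, they
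all miss $N[v]$ with probability at most
$(1-\eps/s)^p\leq e^{-\ell}<1/n$. So for some $J\subseteq I$ of size at
most $p$, all heavy vertices are in $N[J]$.

Consider this choice of $J$. The set $I\sm J$ lies in $G\sm N[J]$, and
no vertex of $S$ is heavy. So $w(I\cap N[S])\leq\eps w(I)$. By
averaging, some $j$ satisfies $w((I\cap X_j)\sm N[S])\leq\eps w(I)$.
Hence $I'=I\sm(J\cup X_j)$ satisfies $w(J)+w(I')\geq(1-2\eps)w(I)$. By
induction, the answer for a particle $A$ has weight at least
$(1-2\eps)^{i-1}w(I'\cap A)$. By Lemma~\ref{l:match}, the combined
answer has weight at least $(1-2\eps)^{i-1}w(I')$. Adding $J$ proves
the claim.

The final ratio is at least $(1-2\eps)^\ell\geq1-\eps_0$. Since
$p=O(\eps_0^{-4}\ell^{14})$, each call makes at most
$(n+1)^p\cdot5nt=2^{O(\eps_0^{-4}\ell^{15})}$ further calls. The depth
is at most $\ell$, which gives the stated time.
\end{proof}

\begin{theorem}
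\label{th:dicho}
Assume the Exponential Time Hypothesis. For every graph $H$, the
following are equivalent:
\begin{itemize}
\item $H$ is subcubic;
\item MWSS has a QPTAS in graphs with no induced subdivision of $H$;
\item MWSS can be solved in time $2^{o(n)}$ in these graphs.
\end{itemize}
\end{theorem}

\begin{proof}
The first statement implies the others by Theorem~\ref{th:algo}. If $H$
has a vertex of degree at least four, then no subcubic graph contains a
subdivision of $H$. In subcubic graphs, the maximum stable set problem
is APX-hard~\cite{ak}, so a QPTAS would solve 3-SAT in quasi-polynomial
time. Under the hypothesis, the problem has no $2^{o(n)}$ time
algorithm in these graphs either~\cite{ipz,js}.
\end{proof}

\noindent{\bf Remark:} When $H$ is not planar, the graphs with no
induced subdivision of $H$ include all planar graphs, so MWSS is
NP-hard for them. When $H$ is planar and subcubic, this obstacle
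disappears. We do not know whether the set $X$ of
Theorem~\ref{th:main} can then be replaced by the union of a
polylogarithmic number of closed neighborhoods, as it can for
subdivided claws with unit masses~\cite{majewski}.

\begin{thebibliography}{99}

\bibitem{ak} P.~Alimonti and V.~Kann. Some APX-completeness results for
cubic graphs. \emph{Theoretical Computer Science}, 237:123--134, 2000.

\bibitem{cppt} M.~Chudnovsky, Ma.~Pilipczuk, Mi.~Pilipczuk and
S.~Thomass\'e. Quasi-polynomial time approximation schemes for the
maximum weight independent set problem in $H$-free graphs.
\emph{SODA 2020}. Full version: arXiv:1907.04585.

\bibitem{cs} M.~Chudnovsky and P.~Seymour. The three-in-a-tree problem.
\emph{Combinatorica}, 30:387--417, 2010.

\bibitem{dpt} N.~Derhy, C.~Picouleau and N.~Trotignon. The
four-in-a-tree problem in triangle-free graphs. \emph{Graphs and
Combinatorics}, 25:489--502, 2009.

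\bibitem{gartland} P.~Gartland, D.~Lokshtanov, T.~Masa\v{r}\'ik,
Ma.~Pilipczuk, Mi.~Pilipczuk and P.~Rz\c{a}\.zewski. Maximum weight
independent set in graphs with no long claws in quasi-polynomial time.
\emph{STOC 2024}.

\bibitem{ipz} R.~Impagliazzo, R.~Paturi and F.~Zane. Which problems
have strongly exponential complexity? \emph{Journal of Computer and
System Sciences}, 63:512--530, 2001.

\bibitem{js} D.~S.~Johnson and M.~Szegedy. What are the least tractable
instances of max independent set? \emph{SODA 1999}.

\bibitem{kl} T.~Korhonen and D.~Lokshtanov. Induced-minor-free graphs:
separators, subexponential algorithms, and improved hardness results.
\emph{SODA 2024}.

\bibitem{lee} J.~R.~Lee. Separators in region intersection graphs.
\emph{ITCS 2017}.

\bibitem{lt} W.~Liu and N.~Trotignon. The $k$-in-a-tree problem for
graphs of girth at least~$k$. arXiv:1309.1279.

\bibitem{majewski} K.~Majewski, T.~Masa\v{r}\'ik, J.~Novotn\'a,
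K.~Okrasa, Ma.~Pilipczuk, P.~Rz\c{a}\.zewski and M.~Soko{\l}owski. Max
weight independent set in graphs with no long claws: an analog of the
Gy\'arf\'as' path argument. \emph{ICALP 2022}. Full version:
arXiv:2203.04836.

\bibitem{matousek} J.~Matou\v{s}ek. Near-optimal separators in string
graphs. \emph{Combinatorics, Probability and Computing}, 23:135--139,
2014.

\end{thebibliography}

\end{document}
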